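\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Img}{\mathrm{Im}}
\newcommand{\TW}{\mathrm{TW}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\lra}{\longrightarrow}

\title[Varieties with arbitrary isolated singularities]
{Rational homotopy of complex varieties\\ with arbitrary isolated singularities}
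\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P62, 32S35, 55S30.}
\keywords{Formality, isolated singularities, weight filtration, Massey products,
complete intersections, toric varieties, intersection cohomology.}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective variety with isolated singularities. We prove that $X$ is formal.
This removes both the normality and the condition on the links from a theorem of Chataur and Cirici.
The result extends to compact K\"ahler spaces, to contractions of subvarieties, and to varieties that
are rational homology manifolds outside a finite set, such as threefolds with rational singularities.
It is optimal: we construct non-formal simply connected normal projective varieties whose singular
locus has any possible positive dimension, and a non-formal terminal toric Fano fourfold.
We also show that complete intersections are formal whatever their singularities, and that the main
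theorem has no analogue in intersection cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Sullivan's functor $\Aa_{pl}$ assigns to a topological space $X$ a commutative differential graded
algebra (cdga) over $\QQ$ whose cohomology is $H^*(X;\QQ)$. One calls $X$ \textit{formal} when
$\Aa_{pl}(X)$ and $(H^*(X;\QQ),0)$ are joined by a string of quasi-isomorphisms. Every Massey product
defined on such a space contains zero, and in the simply connected case the rational homotopy groups
can be read off from the cohomology ring. The basic examples are the compact K\"ahler manifolds, by the
theorem of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}.

Singularities can destroy formality, because the fundamental group of a projective variety can be any
finitely presented group (Simpson \cite{Si}, Kapovich and Koll\'ar \cite{KK}). On the positive side,
projective varieties that are rational homology manifolds are formal (Hain \cite{Ha}, see also
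\cite{MSZ}). So are, more generally, those with pure cohomology \cite{CC1,CH}, and normal projective
varieties are $1$-formal \cite{ADH}. For isolated singularities, the strongest results we know are due
to Chataur and Cirici \cite{CC1}. They prove that a projective variety of dimension $n$ with normal
isolated singularities is formal if the reduced rational cohomology of its links vanishes in degrees
$\leq n-2$. They reach the same conclusion if there is a resolution with smooth exceptional divisor.
In this paper we show that no such condition is needed: \textit{every compact complex algebraic variety
with isolated singularities is formal}. We then show that formality can fail as soon as the singular
locus is a curve, even for very mild singularities.

The paper is organized as follows. In Section \ref{Spure} we realize the pure part of the cohomology of
a compact variety by a morphism of cdga's. This is a variant of a construction of \cite{CC1}, which
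rests on work of Navarro Aznar \cite{Na} and of Cirici and Guill\'en \cite{CG}. Our version uses only the
naturality of the formality theorem of \cite{DGMS}, so it also applies to non-algebraic spaces.

In Section \ref{Ssplit} we prove that a compact variety is formal whenever its classes of lower weight
vanish outside a finite set. These classes then split off as a wedge of spheres. The main theorem,
Theorem \ref{main}, is deduced in Section \ref{Sisolated}. There we also prove formality for threefolds
with rational singularities and, by a separate argument, for complete intersections with arbitrary
singularities. Section \ref{Scontr} treats contractions of subvarieties.

Section \ref{Snonformal} shows that the main theorem is sharp. For all $n$ and $s$ with
$1\leq s\leq n-2$, we construct a non-formal simply connected normal projective variety of dimension $n$
whose singular locus has dimension $s$. If $s\leq n-3$, its singularities can be taken to be terminal.
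Thus the first non-formal normal varieties occur in dimension three, and the first ones with rational
singularities occur in dimension four. We are not aware of earlier examples of either kind.

The work of Chataur and Cirici was motivated by a question of Goresky \cite{Go}, who asked whether
Massey products in the intersection cohomology of a projective variety always vanish. Positive answers
for certain isolated singularities are given in \cite{CST,CC2}. In Section \ref{SIH} we show that the
answer is negative, in the formulation of \cite{CC2}, for a threefold with isolated singularities.

Varieties and complex spaces are reduced, but not necessarily irreducible. A K\"ahler manifold may have
components of different dimensions. Cohomology has rational coefficients unless otherwise indicated.

\section{Simplicial resolutions and the pure part}\label{Spure}

In this section we show that the image of the cohomology of a compact variety in that of a resolution
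maps back to the algebra of forms of the variety. We write $\Aa(Z)$ for the cdga of piecewise
polynomial forms on $Z$ with real coefficients.

\subsection{Thom--Whitney simple and functorial formality}
Let $\Omega_\alpha$ be the cdga of polynomial forms on the $\alpha$-simplex. The
\textit{Thom--Whitney simple} of a strict cosimplicial cdga $A^\bullet$ is the sub-cdga
$s_\TW(A^\bullet)\subset\prod_\alpha A^\alpha\otimes\Omega_\alpha$ of families compatible with the face
maps. It is naturally quasi-isomorphic, as a complex, to the total complex of $A^\bullet$
(\cite{Na}, \S3). Hence $s_\TW$ sends levelwise quasi-isomorphisms to quasi-isomorphisms.

Projection to the first factor is a natural morphism of cdga's $\mathrm{pr}:s_\TW(A^\bullet)\to A^0$.
Let $\varepsilon:C\to A^0$ be a morphism of cdga's that equalizes the two cofaces
$A^0\rightrightarrows A^1$. Then all the composites $\varepsilon_\alpha:C\to A^0\to A^\alpha$ agree, and
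$c\mapsto(\varepsilon_\alpha(c)\otimes1)_\alpha$ is a morphism of cdga's $C\to s_\TW(A^\bullet)$ whose
composite with $\mathrm{pr}$ is $\varepsilon$.

\begin{teo}[\cite{DGMS}, \S6]\label{dgms}
For compact K\"ahler manifolds $M$ there is a string of quasi-isomorphisms between $\Aa(M)$ and
$(H^*(M;\RR),0)$ that is natural for holomorphic maps and induces the identity in cohomology.
\end{teo}

The string consists of the natural comparison between $\Aa(M)$ and the de Rham algebra
(\cite{FHT}, \S11), followed by $\Aa_{dR}(M)\leftarrow\Ker\,d^c\to H^*_{d^c}(M)$.

\subsection{K\"ahler presentations}
The next notion lets us treat varieties and their contractions together.

\begin{defi}
A \textit{K\"ahler presentation} of a compact polyhedron $Z$ is a continuous surjection $f:M\to Z$,
where $M$ is a compact K\"ahler manifold and $M\times_ZM$ is a closed analytic subset of $M\times M$.
Given such a presentation, we set
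$$P(Z):=\Img\left(f^*:H^*(Z)\to H^*(M)\right),\qquad N(Z):=\Ker\left(f^*:H^*(Z)\to H^*(M)\right).$$
\end{defi}

\begin{example}[Spaces of class $\Cc$]\label{classC}
A compact complex space $X$ is of \textit{class $\Cc$} if each irreducible component is the image of a
compact K\"ahler manifold under a bimeromorphic holomorphic map. We call the disjoint union
$f:\wt X\to X$ of these maps a \textit{K\"ahler resolution}. It is a K\"ahler presentation, since $X$ can
be triangulated \cite{Lo}. Compact K\"ahler spaces are of class $\Cc$. So are compact algebraic
varieties, by Chow's lemma and Hironaka's theorem. In the algebraic case we take $\wt X$ projective and
$f$ algebraic, and then by 8.2.5 of \cite{De}
$$N^k(X)=W_{k-1}H^k(X),\qquad P^k(X)\cong Gr^W_kH^k(X).$$
\end{example}

\begin{lem}\label{hypercover}
Let $f:M\to Z$ be a K\"ahler presentation. There is a simplicial compact K\"ahler manifold $Z_\bullet$,
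with $Z_0=M$ and augmented to $Z$ by $f$, such that $\Aa(Z)\to s_\TW(\Aa(Z_\bullet))$ is a
quasi-isomorphism.
\end{lem}
\begin{proof}
We follow Deligne's construction of split proper hypercovers (\cite{De}, \S6.2). Put $M_0=Z_0=M$.
Suppose that $Z_0,\dots,Z_k$ have been constructed, and let $C_{k+1}$ be the next term of their
coskeleton over $Z$. Thus $C_1=M\times_ZM$, while for $k\geq1$
$$C_{k+1}=\{(z_0,\dots,z_{k+1})\in Z_k^{k+2}\;;\;d_iz_j=d_{j-1}z_i\text{ for }i<j\}.$$
In both cases $C_{k+1}$ is a closed analytic subset of a compact K\"ahler manifold. Resolving its
components by blow-ups of the ambient manifold gives a compact K\"ahler manifold $M_{k+1}$ and a
holomorphic surjection $M_{k+1}\to C_{k+1}$. The term $Z_{k+1}$ is the disjoint union of $M_{k+1}$ and
of finitely many degenerate copies of $M_0,\dots,M_k$. All its structure maps are holomorphic.

The result is a proper hypercover of the topological space $Z$, so it satisfies cohomological descent
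(\cite{De}, \S5.3). This means that the map from $\Aa(Z)$ to the total complex of $\Aa(Z_\bullet)$ is a
quasi-isomorphism, and the lemma follows.
\end{proof}

\subsection{The pure part}
For projective varieties and complex coefficients, the following statement is implicit in the proof of
Theorem 3.3 of \cite{CC1}.

\begin{prop}\label{purepart}
Let $f:M\to Z$ be a K\"ahler presentation. There is a morphism
$\sigma:(P(Z)\otimes\RR,0)\to\Aa(Z)$ in the homotopy category of real cdga's such that
$f^*\circ H^*(\sigma)$ is the inclusion into $H^*(M;\RR)$. In particular, $H^*(\sigma)$ is injective and
its image is a complement of $N(Z)\otimes\RR$.
\end{prop}
\begin{proof}
Take $Z_\bullet$ as in Lemma \ref{hypercover}. The two face maps $Z_1\to M$ have the same composite with
$f$, so the inclusion $P(Z)\otimes\RR\subset H^*(M;\RR)$ equalizes the two cofaces of
$H^*(Z_\bullet;\RR)$. Define $\sigma$ by
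$$P(Z)\otimes\RR\lra s_\TW(H^*(Z_\bullet;\RR))\stackrel{\sim}{\longleftrightarrow}
s_\TW(\Aa(Z_\bullet))\stackrel{\sim}{\longleftarrow}\Aa(Z),$$
where the middle string is obtained by applying $s_\TW$ to the string of Theorem \ref{dgms}. The
projection $\mathrm{pr}$ commutes with the arrows of this middle string. It restricts to the inclusion
on $P(Z)\otimes\RR$ and to $f^*$ on $\Aa(Z)$, which gives the claim.
\end{proof}

\section{Purity outside a finite set implies formality}\label{Ssplit}

We now show that $Z$ is formal if the classes in $N(Z)$ are supported at finitely many points. The idea
is to push the pure part away from a contractible set containing these points, and to represent the
other classes by forms $\eta\,dt$ on a collar of that set. Forms of this type already appear in the
proofs of \S4 of \cite{CC1}, where the remaining products are controlled by bidegrees. In topological
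terms, our argument uses the classical pinch map of a mapping cone.

Let $C$ be a cdga whose degree zero part is the ground field, and let $N$ be a vector space graded in
positive degrees. We denote by $C\vee N$ the cdga $C\oplus N$ in which $dN=0$ and
$N\cdot(C^{>0}\oplus N)=0$. It models the one-point union with a wedge of spheres.

\begin{lem}\label{splitting}
Let $Z$ be a connected compact polyhedron and $\Sigma\subset Z$ a finite set. Let
$N\subset H^{>0}(Z;\RR)$ be a graded subspace that restricts to zero on $Z-\Sigma$. Let $P$ be a graded
commutative algebra with $P^0=\RR$, and let $\sigma:(P,0)\to\Aa(Z)$ be a morphism in the homotopy
category such that
$$H^*(\sigma)+\mathrm{incl}:P\oplus N\lra H^*(Z;\RR)$$
is bijective. Then this bijection is induced by a string of quasi-isomorphisms between $(P\vee N,0)$ and
$\Aa(Z)$.
\end{lem}
\begin{proof}
Triangulate $Z$ so that the points of $\Sigma$ are vertices, and let $\Gamma$ be a maximal tree in the
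$1$-skeleton. In the second barycentric subdivision, let $T$ be the union of the closed simplices that
meet $\Gamma$, and let $K$ be the union of those that do not. Then $Z=K\cup T$, the regular neighborhood
$T$ is contractible, and $K\subset Z-\Sigma$. Put $L=K\cap T$. We use polynomial forms on this
triangulation, so that $\Aa(Z)=\Aa(K)\times_{\Aa(L)}\Aa(T)$ and all restriction maps are surjective.

Consider the cdga
$$E:=\left\{(x,\omega,y)\in\Aa(K)\times(\Aa(L)\otimes\Lambda(t,dt))\times\Aa(T)\;;\;
\omega|_{t=0}=x|_L,\ \omega|_{t=1}=y|_L\right\}.$$
By Mayer--Vietoris, the morphism $c:\Aa(Z)\to E$ given by $z\mapsto(z|_K,z|_L,z|_T)$ is a
quasi-isomorphism.

We first choose representatives for $N$. The projection $E\to\Aa(K)\times\Aa(T)$ is onto. Its kernel
consists of the triples $(0,\omega,0)$ with $\omega$ vanishing at $t=0$ and $t=1$. Every cohomology class
of this kernel has a representative $(0,\eta\,dt,0)$ with $\eta\in\Aa(L)$ closed. The classes in $N$
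vanish on $K$ by assumption, and on $T$ because they have positive degree. Choosing a homogeneous basis
of $N$, we obtain a linear map $\nu:N\to E$ such that $\nu(n)=(0,\eta_n\,dt,0)$ is a cocycle
representing $n$.

We next choose representatives for $P$. Let $R\subset\Aa(Z)$ be the sub-cdga of forms whose restriction
to $T$ is a constant function. Since $T$ is contractible, this inclusion is a quasi-isomorphism. Let
$\mu:\Mm\to(P,0)$ be a minimal Sullivan model, so that $\Mm^0=\RR$. By the lifting property of Sullivan
algebras (\cite{FHT}, \S12), there is a morphism of cdga's $\varphi:\Mm\to R$ with
$H^*(\varphi)=H^*(\sigma)\circ H^*(\mu)$. If $m\in\Mm$ has positive degree, then $\varphi(m)$ vanishes on
$T$, and hence on $L$. Therefore $c\varphi(m)=(\varphi(m)|_K,0,0)$.

It follows that $c\varphi(m)\cdot\nu(n)=0$ for all $m\in\Mm^{>0}$ and $n\in N$. Also
$\nu(n)\cdot\nu(n')=0$, because $dt\cdot dt=0$. So $c\varphi+\nu:\Mm\vee N\to E$ is a morphism of cdga's,
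and it is a quasi-isomorphism by the hypothesis on $\sigma$. The required string is
$$P\vee N\xleftarrow{\ \mu\oplus1\ }\Mm\vee N\xrightarrow{\ c\varphi+\nu\ }E\xleftarrow{\ c\ }\Aa(Z).
\qedhere$$
\end{proof}

\begin{teo}\label{criterion}
Let $Z$ be a connected compact polyhedron with a K\"ahler presentation. Suppose that $N(Z)$ restricts to
zero on the complement of some finite set. Then $Z$ is formal, and there is an isomorphism of algebras
$H^*(Z)\cong P(Z)\vee N(Z)$.
\end{teo}
\begin{proof}
Since $Z$ is connected, $P^0(Z)=\QQ$ and $N^0(Z)=0$. By Proposition \ref{purepart} and Lemma
\ref{splitting}, the cdga $\Aa(Z)$ is quasi-isomorphic to one with zero differential, so it is formal.
A rational cdga with connected cohomology of finite type is formal if it becomes formal after a field
extension (\cite{Su}, \S12, see also \cite{HS}). Hence $Z$ is formal.

Lemma \ref{splitting} also shows that $N(Z)$ annihilates $H^{>0}(Z)$, and that it meets the subspace
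$H^{>0}(Z)\cdot H^{>0}(Z)$ only in zero. Indeed, both assertions may be checked over $\RR$. Choose a
graded complement of $N(Z)$ in $H^*(Z)$ containing this subspace. It is a subalgebra, and $f^*$ maps it
isomorphically onto $P(Z)$.
\end{proof}

By Example \ref{classC}, the criterion can be stated in terms of weights. For $\Sigma=\emptyset$ it
reduces to the known fact that purity implies formality.

\begin{cor}
Let $X$ be a connected compact algebraic variety. If there is a finite set $\Sigma\subset X$ such that
$W_{k-1}H^k(X)\to H^k(X-\Sigma)$ is zero for every $k$, then $X$ is formal.
\end{cor}

\section{Formality of varieties with isolated singularities}\label{Sisolated}

In this section we prove the main theorem and give some applications. We call a complex space a
\textit{$\QQ$-homology manifold} if each connected component has some pure dimension $n$ and has, at
every point, the rational local cohomology of $\CC^n$. Smooth spaces and spaces with quotient
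singularities have this property. The following lemma is a standard consequence of Poincar\'e duality.

\begin{lem}\label{injective}
Let $f:\wt X\to X$ be a K\"ahler resolution and let $U\subset X$ be an open subset that is a
$\QQ$-homology manifold. Then $N(X)$ restricts to zero on $U$.
\end{lem}
\begin{proof}
We may assume that $U$ is connected, of dimension $n$. Cap product with the fundamental class is an
isomorphism $H^k(U)\cong H^{BM}_{2n-k}(U)$ onto Borel--Moore homology. The map $\wt U:=f^{-1}(U)\to U$ is
proper and bimeromorphic, so $f_*(f^*x\cap[\wt U])=x\cap[U]$ for all $x\in H^*(U)$. Hence
$H^*(U)\to H^*(\wt U)$ is injective. As $N(X)$ vanishes on $\wt U$, it vanishes on $U$.
\end{proof}

\begin{teo}\label{main}
Let $X$ be a compact complex algebraic variety or, more generally, a compact complex space of class
$\Cc$. If $X$ has isolated singularities, then $X$ is formal. The same holds if the complement of a
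finite subset of $X$ is a $\QQ$-homology manifold. If moreover $X$ is connected, then $\Aa_{pl}(X)$ is
quasi-isomorphic to $(P(X)\vee N(X),0)$.
\end{teo}
\begin{proof}
A finite product of formal cdga's is formal, so we may treat each connected component separately. By
Lemma \ref{injective}, $N(X)$ vanishes outside a finite set. Theorem \ref{criterion} now applies.
\end{proof}

A wedge of formal spaces is formal. So the last assertion has the following meaning.

\begin{cor}
Let $X$ be a simply connected compact algebraic variety with isolated singularities. Let $X_0$ be the
simply connected formal space with cohomology ring $\bigoplus_kGr^W_kH^k(X)$. Then $X$ has the rational
homotopy type of
$$X_0\vee\bigvee_{k}\,(S^k)^{\vee r_k},\qquad r_k=\dim W_{k-1}H^k(X).$$
\end{cor}

\begin{example}[Hilbert modular varieties]
The Baily--Borel compactification of a Hilbert modular variety of dimension $n$ is obtained by adding
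finitely many cusps to a variety with quotient singularities. It is therefore formal. The link of a cusp
has first Betti number $n-1$, so the condition on links in \cite{CC1} fails for $n\geq3$. The same
argument applies to compactified arithmetic quotients of the complex ball.
\end{example}

Theorem \ref{main} also covers some singular loci of positive dimension.

\begin{teo}\label{threefolds}
Every compact algebraic threefold with rational singularities is formal. In particular, this holds for
threefolds with log terminal singularities and for compact toric threefolds.
\end{teo}
\begin{proof}
Choose an algebraic Whitney stratification of the threefold $X$ with connected strata. Since $X$ is
normal, the strata in its singular locus have dimension at most one. By Theorem \ref{main}, it suffices
to compute the local cohomology along such a stratum $S$ of dimension one.

Let $V$ be an affine open set meeting $S$, and let $g:\wt V\to V$ be a resolution. A general hyperplane
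section $H\subset V$ meets $S$ and is transverse to all strata, and $\wt H=g^{-1}(H)$ is a resolution of
$H$. From $Rg_*\Oo_{\wt V}=\Oo_V$ and the exact sequence
$0\to\Oo_{\wt V}\to\Oo_{\wt V}\to\Oo_{\wt H}\to0$ we get $Rg_*\Oo_{\wt H}=\Oo_H$. So the surface $H$ has
rational singularities.

The exceptional divisor of a good resolution of a rational surface singularity is a tree of rational
curves with negative definite intersection matrix. Its link is therefore a rational homology sphere. By
topological triviality along $S$, each point of $S$ has a neighborhood homeomorphic to the product of
$\RR^2$ with the cone on a rational homology $3$-sphere. Hence $X$ is a $\QQ$-homology manifold away from
the strata of dimension zero.
\end{proof}

Complete intersections with isolated singularities were shown to be formal in \cite{CC1}. In this case
the assumption on the singularities can be dropped altogether, for reasons of degree.

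\begin{teo}\label{ci}
Let $X\subset\CC\PP^r$ be a projective variety of dimension $n$ such that $H^k(\CC\PP^r)\to H^k(X)$ is an
isomorphism for all $k<n$. Then $X$ is formal. In particular, all projective hypersurfaces and all
set-theoretic complete intersections are formal.
\end{teo}
\begin{proof}
For $n\leq1$ we apply Theorem \ref{main}, so let $n\geq2$. Choose a cocycle representing the hyperplane
class. It defines a morphism $\QQ[h]\to\Aa_{pl}(X)$ with $|h|=2$. In cohomology this morphism is
bijective in degrees $<n$. It is injective in degrees $\leq2n$, since $h^n\neq0$ on $X$, and in
particular in degrees $n$ and $n+1$. The inductive construction of a relative Sullivan model therefore
gives a quasi-isomorphism
$$\Mm=(\QQ[h]\otimes\Lambda V,d)\lra\Aa_{pl}(X),\qquad V=V^{\geq n},\quad dV^n=0.$$

The differential is $\QQ[h]$-linear. Its image is a graded submodule of a free graded $\QQ[h]$-module
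that is bounded below, so it is free. Hence there is a $\QQ[h]$-linear retraction $\Mm\to\Ker\,d$ of
degree zero. Composing with the projection to cohomology gives a $\QQ[h]$-linear chain map
$\phi:\Mm\to(H^*(X),0)$ that sends each cocycle to its class.

We claim that $\phi$ is multiplicative. As $\phi$ is $\QQ[h]$-linear and $\phi(1)=1$, it suffices to
check that $\phi(vw)=\phi(v)\phi(w)$ for homogeneous $v,w\in\Lambda^{\geq1}V$. Both have degree at least
$n$. If $|v|+|w|>2n$, then both sides lie in $H^{>2n}(X)=0$. Otherwise $v,w\in V^n$ are cocycles, and
$\phi(vw)=[vw]=[v][w]$. So $\phi$ is a quasi-isomorphism of cdga's.

Finally, suppose that $X$ is cut out set-theoretically by $r-n$ equations. Then $\CC\PP^r-X$ is a union
of $r-n$ smooth affine open sets of dimension $r$. By the Andreotti--Frankel theorem and
Mayer--Vietoris, its homology vanishes in degrees $\geq2r-n$. By duality $H^k(\CC\PP^r,X)=0$ for
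$k\leq n$, so the hypothesis holds.
\end{proof}

\section{Contractions of subvarieties}\label{Scontr}

Let $X$ be a compact complex space and let $Y$ be the union of pairwise disjoint closed analytic subsets
$Y_1,\dots,Y_l$. We write $X/Y$ for the space obtained by collapsing each $Y_i$ to a point. It need not
be a complex space. For $X$ projective and $Y$ containing the singular locus, Theorem 5.3 of \cite{CC1}
gives formality of $X/Y$ under any one of four additional conditions. None of them is necessary.

\begin{teo}
If $X$ is of class $\Cc$ and $X-Y$ is a $\QQ$-homology manifold, then $X/Y$ is formal.
\end{teo}
\begin{proof}
We may assume that $Z=X/Y$ is connected. The pair $(X,Y)$ can be triangulated \cite{Lo}. So $Z$ is a
compact polyhedron, obtained by removing open regular neighborhoods of the $Y_i$ and coning off their
boundaries. Let $f:\wt X\to X$ be a K\"ahler resolution. The set
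$$\wt X\times_Z\wt X=(\wt X\times_X\wt X)\cup\bigcup_if^{-1}(Y_i)\times f^{-1}(Y_i)$$
is closed and analytic, so $\wt X\to Z$ is a K\"ahler presentation. The pull-back to $X$ of a class in
$N(Z)$ lies in $N(X)$. By Lemma \ref{injective} it vanishes on $X-Y$, which is the complement of a finite
subset of $Z$. We conclude by Theorem \ref{criterion}.
\end{proof}

\begin{example}[One-point compactifications]
Let $U$ be a non-compact smooth algebraic variety. By Nagata's theorem $U=X-Y$, with $X$ a compact variety
and $Y$ a closed subvariety. Taking $l=1$, we find that the one-point compactification of $U$ is formal,
although $U$ itself need not be.
\end{example}

\section{Non-formal varieties with non-isolated singularities}\label{Snonformal}

In this section we show that Theorems \ref{main} and \ref{threefolds} are sharp. The examples are fiber
bundles over a projective space. Their fibers have isolated singularities and carry a circle action that
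is not equivariantly formal in the sense of \cite{GKM}.

Let $F$ be a connected projective variety, invariant under a linear action of $\CC^*$ on the ambient
projective space. Such an action has a fixed point in $F$. For $s\geq1$ put
$$X_s(F):=\left((\CC^{s+1}-\{0\})\times F\right)/\CC^*=(S^{2s+1}\times F)/S^1.$$
This is a Zariski locally trivial bundle over $\CC\PP^s$ with fiber $F$. It is projective, being closed in
the projectivization of a sum of line bundles. It is also a subspace of the Borel construction
$(S^\infty\times F)/S^1$, whose cohomology $H^*_{S^1}(F)$ is a module over $H^*(BS^1)=\QQ[u]$.

\begin{lem}\label{massey}
Suppose that $\wt\kappa\in H^*_{S^1}(F)$ is a homogeneous class with $u\wt\kappa=0$, whose image
$\kappa_F\in H^*(F)$ is non-zero. Let $a$ and $\kappa$ be the restrictions of $u$ and $\wt\kappa$ to
$X=X_s(F)$. Then the Massey product $\langle a^s,a,\kappa\rangle$ is defined and does not contain zero.
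In particular, $X$ is not formal.
\end{lem}
\begin{proof}
Let $p:S^{2s+1}\times F\to X$ be the quotient map. Then $p^*a=0$. Also $p^*\kappa=1\otimes\kappa_F$,
because this class extends to $S^\infty\times F$. We omit pull-backs of forms from the notation.

On $\CC\PP^s$, choose a cocycle $\alpha$ representing $u$ and a form $\nu$ with $d\nu=\alpha^{s+1}$. On
$S^{2s+1}$, choose $e$ with $de=\alpha$. By the Gysin sequence, $\theta=[\nu-\alpha^se]$ generates
$H^{2s+1}(S^{2s+1})$. On $X$, choose a cocycle $\chi$ representing $\kappa$ and a form $\xi$ with
$d\xi=\alpha\chi$. The Massey product is the coset
$$[\nu\chi-\alpha^s\xi]+a^s\cdot H^{|\kappa|+1}(X)+H^{2s+1}(X)\cdot\kappa.$$
On $S^{2s+1}\times F$ we have
$$\nu\chi-\alpha^s\xi=(\nu-\alpha^se)\chi-\alpha^s(\xi-e\chi).$$
The last term is exact, since $\alpha^s$ is exact and $\xi-e\chi$ is closed. Hence
$p^*[\nu\chi-\alpha^s\xi]=\theta\otimes\kappa_F$.

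If $x_0\in F$ is a fixed point, then the restriction of $p$ to $S^{2s+1}\times\{x_0\}$ factors through
$\CC\PP^s$, which has no odd cohomology. So $p^*H^{2s+1}(X)\subset1\otimes H^*(F)$. It follows that $p^*$
maps the indeterminacy into $1\otimes H^*(F)$. The pull-back of every element of the Massey product thus
has the non-zero component $\theta\otimes\kappa_F$.
\end{proof}

We now construct the fibers. Let $B\subset\CC\PP^r$ be a connected smooth projective variety of dimension
$m-1\geq1$, with hyperplane class $h$ and affine cone $\wh B\subset\CC^{r+1}$. Given a quadratic form $q$
that does not vanish identically on $B$, define
$$F(B,q):=\{[x:y:z]\in\CC\PP^{r+2}\;;\;z\in\wh B,\ xy=q(z)\}.$$
The open sets $F_+=\{x\neq0\}$ and $F_-=\{y\neq0\}$ are both isomorphic to $\wh B$, with vertices
$p_+=[1:0:0]$ and $p_-=[0:1:0]$. The complement of $\{p_+,p_-\}$ is the hypersurface $xy=q$ in the total
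space of $\Oo_B(1)\oplus\Oo_B(1)$. It is singular exactly at the points with $x=y=0$ lying over singular
points of the divisor $Q=B\cap\{q=0\}$. The variety $F(B,q)$ is irreducible of dimension $m$.

\begin{teo}\label{nonformal}
Suppose that there is a non-zero class $\beta\in H^{m-1}(B)$ with $h\beta=0$, and choose $q$ so that $Q$
is smooth. Let $\CC^*$ act on $F=F(B,q)$ by $\lambda[x:y:z]=[\lambda^{-1}x:\lambda y:z]$. Then for every
$s\geq1$ the projective variety $X_s(F)$ is not formal. Its singular locus consists of two disjoint copies
of $\CC\PP^s$, along which it is locally isomorphic to $\wh B\times\CC^s$. If $\wh B$ is normal, then
$X_s(F)$ is normal and simply connected.
\end{teo}
\begin{proof}
The existence of $\beta$ implies that $B$ is not a linear subspace. So the singular points of $F$ are
exactly the fixed points $p_\pm$, and the description of the singular locus follows. If $\wh B$ is normal,
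then so is $F$. The fundamental group of a non-empty Zariski open subset of an irreducible normal variety
surjects onto that of the variety (\cite{FL}, 0.7). Since $F_+$ is contractible, $F$ and $X_s(F)$ are then
simply connected.

Consider the invariant open cover $F=F_+\cup(F-\{p_+\})$. The intersection of the two sets is
$\wh B-\{0\}$, on which $\CC^*$ acts by scalars. Its equivariant cohomology is therefore $H^*(B)$, with $u$
acting as $\pm h$. Let $\wt\kappa\in H^m_{S^1}(F)$ be the image of $\beta$ under the Mayer--Vietoris
connecting map. This map is $\QQ[u]$-linear, so $u\wt\kappa=0$. By Lemma \ref{massey}, it remains to show
that $\kappa_F\neq0$.

Let $\pi:\wh B-\{0\}\to B$ be the projection. Then $\kappa_F$ is the image of $\pi^*\beta$ under the
ordinary connecting map. Suppose that $\kappa_F=0$. As $F_+$ is contractible and $m-1>0$, the class
$\pi^*\beta$ extends to $F-\{p_+\}$. This open set contains the contractible set $F_-$. Hence $\pi^*\beta$
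vanishes on
$$F_+\cap F_-=\pi^{-1}(B-Q).$$
The $\CC^*$-bundle $\pi$ has zero rational Euler class over $B-Q$, because $2h=[Q]$. So $\beta$ vanishes
on $B-Q$, and it lies in the image of the Gysin map $H^{m-3}(Q)\to H^{m-1}(B)$. By the Lefschetz hyperplane
theorem, this image is $h\cdot H^{m-3}(B)$. Write $\beta=h\beta'$. Then $h^2\beta'=0$, and the hard
Lefschetz theorem gives $\beta'=0$. This contradicts $\beta\neq0$.
\end{proof}

The singular locus has codimension at least two in a normal variety, and at least three in a terminal one.
The ranges in the next statement are therefore the largest possible.

\begin{cor}
For $1\leq s\leq n-2$ there is a non-formal simply connected normal projective variety of dimension $n$,
with hypersurface singularities, whose singular locus is smooth of dimension $s$. For $1\leq s\leq n-3$ it
can be chosen with terminal singularities.
\end{cor}
\begin{proof}
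Put $m=n-s\geq2$. Let $B\subset\CC\PP^m$ be a smooth hypersurface of degree $d$, where $d=2$ if $m=3$ and
$d=3$ otherwise. The primitive part of $H^{m-1}(B)$ has dimension
$$\frac{(d-1)^{m+1}+(-1)^{m+1}(d-1)}{d}>0,$$
and $\wh B$ is a normal hypersurface. So Theorem \ref{nonformal} applies. Blowing up the vertex resolves
$\wh B$, with one exceptional divisor of discrepancy $m-d$. This is positive for $m\geq3$, so $\wh B$ and
$\wh B\times\CC^s$ are then terminal.
\end{proof}

For a smooth complete intersection $B$, the hypothesis of Theorem \ref{nonformal} fails only when $\wh B$
is a $\QQ$-homology manifold. A compact variety with no other transverse singularity is then formal by
Theorem \ref{main}. So for cones over complete intersections, the two theorems decide exactly which
transverse singularities allow non-formality.

\begin{example}[A toric Fano fourfold]
Let $F\subset\CC\PP^5$ be defined by $x_1y_1=x_2y_2=x_3y_3$. This is a toric threefold whose singularities
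are six ordinary double points. Let $\CC^*$ act by $\lambda[x:y]=[x:\lambda y]$. We claim that $X=X_1(F)$,
which is a toric fourfold with Gorenstein terminal singularities, is Fano and not formal.

The invariant open sets $F_x=\{x\neq0\}$ and $F_y=\{y\neq0\}$ cover $F$, and each retracts onto a
projective plane. Their intersection is a principal $\CC^*$-bundle over the sextic del Pezzo surface
$S\subset\CC\PP^2\times\CC\PP^2$ given by the same equations. Its Euler class is $\pm(h_x-h_y)$, where
$h_x$ and $h_y$ are the two hyperplane classes. We have $b_2(S)=4$, $h_x^2=h_y^2=1$ and $h_xh_y=2$. Hence
there is a class $\beta\in H^2(S)$ that is orthogonal to $h_x$ and $h_y$ and does not lie in their span.

Let $\wt\kappa\in H^3_{S^1}(F)$ be the image of $\beta\in H^2_{S^1}(F_x\cap F_y)=H^2(S)$ under the
connecting map. Then $u\wt\kappa=0$. Moreover $\kappa_F\neq0$, because
$H^2(F_x\cap F_y)=H^2(S)/\QQ(h_x-h_y)$ and the images of $H^2(F_x)$ and $H^2(F_y)$ are spanned by $h_x$ and
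$h_y$. By Lemma \ref{massey}, $X$ is not formal.

In the ambient $\CC\PP^5$-bundle over $\CC\PP^1$, let $a$ be the class of a fiber and $\zeta$ the class of
$\{x_i=0\}$. Then $\{y_i=0\}$ has class $\zeta+a$, and the anticanonical class is $6\zeta+5a$. Since $X$ is
cut out by two divisors of class $2\zeta+a$, we get $-K_X=2(\zeta+a)+a$. This class is ample, because the
linear systems $|a|$ and $|\zeta+a|$ embed the bundle in $\CC\PP^1\times\CC\PP^8$.
\end{example}

\section{Massey products in intersection cohomology}\label{SIH}

Let $X$ be a projective variety of dimension $n$ with isolated singularities and regular part $U$. Its
\textit{perverse algebraic model} \cite{CST,CC2} consists of complexes $I\Aa_{\ov p}(X)$ for
$0\leq p\leq2n-2$, which compute intersection cohomology, together with products
$I\Aa_{\ov p}\otimes I\Aa_{\ov q}\to I\Aa_{\ov{p+q}}$ for $p+q\leq2n-2$. There are maps
$I\Aa_{\ov p}(X)\to\Aa_{pl}(U)$, compatible with products, that induce isomorphisms
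$IH^k_{\ov p}(X)\cong H^k(U)$ for $k\leq p$. Following \cite{CC2}, $X$ is \textit{GM-intersection-formal}
if this structure is quasi-isomorphic to its cohomology. It is proved there that surfaces with isolated
singularities have this property over $\CC$. One might hope to strengthen Theorem \ref{main} in this way in
all dimensions, but this already fails for threefolds.

\begin{teo}
There is a normal projective threefold $X$ with isolated singularities, and there are classes
$a_1,a_2\in IH^1_{\ov1}(X;\CC)$ and $b\in IH^2_{\ov2}(X;\CC)$, such that the Massey product
$\langle a_1,b,a_2\rangle\subset IH^3_{\ov4}(X;\CC)$ is defined and does not contain zero. In particular,
$X$ is not GM-intersection-formal, even over $\CC$.
\end{teo}
\begin{proof}
Let $C\subset\CC\PP^2$ be a smooth cubic and let $B=C\times C\subset\CC\PP^8$ be its square in the Segre
embedding. Let $g$ be a quadratic form on $\CC\PP^2$ with six simple zeros on $C$, and let $\ell$ be a
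non-zero linear form. We write $g_i$ and $\ell_i$ for their pull-backs from the $i$-th factor. The section
$g_1g_2$ is the restriction of a quadratic form $q$ on $\CC\PP^8$. Put $X=F(B,q)$. Its singularities are
the two normal cone points $p_\pm$ and $36$ ordinary double points, which lie over $\{g_1=g_2=0\}$. Let
$\pi=(\pi_1,\pi_2):U\to C\times C$ be the projection of the regular part. We first find a non-trivial
Massey product in the complex de Rham algebra of $U$.

Let $\Delta\subset C$ be the interior of a closed disc, containing all zeros of $g\ell$. Choose a smooth
simple loop $\gamma\subset C-\ov\Delta$ that is not null-homologous in $C$. Choose a closed $1$-form
$\alpha$ on $C$ that vanishes on $\Delta$ and satisfies $\int_\gamma\alpha=1$. Put $\alpha_i=\pi_i^*\alpha$.

Consider the rational function $w=x/(\ell_1\ell_2)$ on $U$. Since $xy=g_1g_2$, its divisor can be written as
$D_1+D_2$, with $D_i$ supported in $\{g_i\ell_i=0\}\subset\pi_i^{-1}(\Delta)$. Let $\tau_i$ be the canonical
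meromorphic section of $\Oo_U(D_i)$. By a partition of unity, this bundle has a connection for which
$\tau_i$ is parallel on a neighborhood of $U-\pi_i^{-1}(\Delta)$. Its curvature $\beta_i$ is a closed
$2$-form supported in $\pi_i^{-1}(\Delta)$, so $\alpha_i\beta_i=0$. The section $w^{-1}\tau_1\otimes\tau_2$
trivializes $\Oo_U(D_1+D_2)$. The connection form $e$ in this trivialization satisfies
$$de=\beta_1+\beta_2,\qquad e=-dw/w\ \text{ over }(C-\ov\Delta)\times(C-\ov\Delta).$$
Put $a_i=[\alpha_i]$ and $b=[\beta_1]$. We have $\alpha_1\beta_1=0$ and $\beta_1\alpha_2=d(e\alpha_2)$. So the
Massey product $\langle a_1,b,a_2\rangle$ in $U$ is the coset
$$[\alpha_1e\alpha_2]+a_1\cdot H^2(U;\CC)+H^2(U;\CC)\cdot a_2.$$

Fix a Hermitian metric on $\Oo_B(1)$. Let $\Theta\subset U$ be the set of points over $\gamma\times\gamma$
with $|x|=|y|$. The map $(\pi,w/|w|)$ identifies $\Theta$ with the torus $\gamma\times\gamma\times S^1$.
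Hence the integral of $\alpha_1e\alpha_2$ over $\Theta$ equals $\pm2\pi\sqrt{-1}$.

We claim that the indeterminacy integrates to zero over $\Theta$. For $v\in H^2(U;\CC)$ we have
$\int_\Theta a_1v=\pm\int_{\Theta_1}v$, where $\Theta_1=\Theta\cap\pi_1^{-1}(c)$ and $c\in\gamma$. Let
$I\subset C$ be an arc from $c$ to a zero of $g$, containing no other zero. Over $I\times\gamma$, the set
$\{|x|=|y|\}$ has circles as fibers, and these shrink to points over the end of $I$. It is thus a solid
torus with boundary $\Theta_1$. It lies in $U$, because $g$ has no zero on $\gamma$. So
$\int_{\Theta_1}v=0$. By symmetry $\int_\Theta va_2=0$ as well. This proves the claim, and the Massey
product in $U$ does not contain zero.

Finally, $IH^k_{\ov k}(X)\cong H^k(U)$ for $k=1,2,3$. So $a_i$ and $b$ lift to perversities $\ov1$ and
$\ov2$, and the products $a_1b$ and $ba_2$ vanish in $IH^3_{\ov3}(X;\CC)$. Since $2n-2=4$, the Massey product
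is defined in $IH^3_{\ov4}(X;\CC)$. It maps into the Massey product computed above, so it does not contain
zero. Massey products are preserved by quasi-isomorphisms of perverse algebras, and they contain zero when
the differential vanishes. Hence $X$ is not GM-intersection-formal over $\CC$.
\end{proof}

\end{document}
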